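\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\sigmabar}{\overline{\sigma}}
\newcommand{\epsbar}{\overline{\varepsilon}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\semis}{\mathrm{ss}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
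\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{Breuil's lattice conjecture without patching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Breuil's conjecture on the lattice that the cohomology of a Shimura curve or Shimura set induces on a tame type, for every odd prime $p$ and with no Taylor--Wiles hypothesis. The proof does not use patching. It works at any tame level, allows $p$ to ramify, and needs only that either the residual local Galois representation or the type be generic. For Shimura curves we also prove a form of the conjecture for residually reducible Galois representations. An example shows that in the residually reducible case the local Galois representation need not determine the lattice, so the one remaining global hypothesis cannot be dropped.
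\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Breuil's conjecture}
Let $F$ be a totally real field, and let $v$ be a place of $F$ above an odd prime $p$, with ramification index $e$ and residue degree $f$. Let $D$ be a quaternion division algebra over $F$ which is split at $v$ and at no more than one infinite place. Consider a cuspidal automorphic representation $\pi$ of $D^\times$ of parallel weight two, with Galois representation $r_\pi$, and put $\rhobar=\rbar_\pi|_{G_{F_v}}$. Suppose that $\pi_v$ contains the tame type $\sigma(\tau)$, where $\tau=\eta\oplus\eta'$ with $\eta\ne\eta'$. The integral cohomology of the Shimura curve or Shimura set of $D$ then cuts out a lattice $\sigma^\circ(\pi)$ in $\sigma(\tau)$. In general $\pi_v$ does not determine this lattice, but the hoped-for $p$-adic Langlands correspondence for $\GL_2(F_v)$ suggests that $r_\pi|_{G_{F_v}}$ should.

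Breuil \cite[Conj.~1.2]{Bre} made this precise when $e=1$, $\tau$ is a principal series type, $\rbar_\pi$ is irreducible and $\rhobar$ is generic. The $\eta$-part of the Dieudonn\'e module of a $G_F$-stable lattice $T\subset r_\pi$ is a sum of lines $M_{\eta,j}(T)$, and Frobenius satisfies $\varphi M_{\eta,j+1}(T)=x_jM_{\eta,j}(T)$ for certain scalars $x_j$. The lattices in $\sigma(\tau)$ with irreducible cosocle can be labelled $\Lambda_J$, for certain subsets $J$ of $\Z/f\Z$. The conjecture is that $\sigma^\circ(\pi)$ is homothetic to
\begin{equation}\label{eq:breuil}
\sum_J\Bigl(\prod_{j\in J}x_j\Bigr)\Lambda_J .
\end{equation}

Emerton, Gee and Savitt \cite[Thm.~8.2.1]{EGS} proved this, together with an analogue for cuspidal types, by Taylor--Wiles--Kisin patching. They assume that $p\ge5$, that $\rbar_\pi|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that its projective image is not $A_5$ if $p=5$. Their theorem has since been extended to $\GL_3$ \cite{Le18,LLHLM} and to higher Hodge--Tate weights \cite{Chan}. These extensions also rest on patching, and concern generic representations of unramified local fields. The non-generic case is raised as a problem in \cite{LHMM}.

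We will define what it means for $\rhobar$, or for $\tau$, to be generic at an embedding $i$ (Definition~\ref{defn:generic}). When $e=1$, the representation $\rhobar$ is generic at every $i$ exactly when it is generic in the sense of \cite{Bre,EGS}. The type $\tau$ is generic at every $i$ exactly when the base $p$ digits of $\eta/\eta'$ lie in $[e,p-1-e]$ and are not all equal to the same endpoint. Our main result is the following (Theorem~\ref{thm:main}).

\begin{ithm}\label{ithm:A}
Suppose that $\rbar_\pi$ is absolutely irreducible, and that for each $i$ at least one of $\rhobar$ and $\tau$ is generic at $i$. Then, at any tame level, $\sigma^\circ(\pi)$ is homothetic to \eqref{eq:breuil} if $\tau$ is a principal series type, and to the analogous lattice of Definition~\ref{defn:lattice} if $\tau$ is cuspidal.
\end{ithm}

No representation is generic when $p=2$, so this proves Breuil's conjecture in full. It also extends the conjecture to ramified $F_v$ and, for generic types, to all $\rhobar$. We do not determine the lattice when $\rhobar$ and $\tau$ both fail to be generic at the same embedding, which is always the case if $e>(p-1)/2$.

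\subsection{Reducible residual representations}
If $\rbar_\pi$ is reducible then $r_\pi$ has several homothety classes of stable lattices, and the $x_j$ may depend on which one is chosen. In the case of a Shimura curve there is still a natural statement. Fix a copy of $r_\pi\otimes\sigma(\tau)$ in the cohomology, and let $T_J\subset r_\pi$ be the largest lattice for which $T_J\otimes\Lambda_J$ is integral. We prove the following (Theorem~\ref{thm:eigenform}; see Section~\ref{ss:JH} for the terminology).

\begin{ithm}\label{ithm:B}
Suppose that $D$ is indefinite, that $\rbar_\pi^{\semis}$ is not a twist of $1\oplus\epsbar$, and that $\tau$ is regular. Suppose that at each of $j$ and $j+1$, one of $\rhobar$ and $\tau$ is generic. If $J'$ is obtained from $J$ by adding $j$, then
\[\varphi M_{\eta,j+1}(T_J)=M_{\eta,j}(T_{J'}).\]
\end{ithm}

On the other hand, the assertion that the lattice is local does not survive (Theorem~\ref{thm:counter}).

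\begin{ithm}\label{ithm:C}
Let $F=\Q(\sqrt5)$ and $p=7$, and let $D$ be ramified exactly at infinity. There are $\pi$ and $\pi'$ with $r_\pi|_{G_{F_v}}\cong r_{\pi'}|_{G_{F_v}}$, and with $\rhobar$ and $\tau$ generic, such that $\sigma^\circ(\pi)$ and $\sigma^\circ(\pi')$ are not homothetic.
\end{ithm}

Here $\rbar_\pi$ is reducible. The representation $\rbar_{\pi'}$ is irreducible but violates the Taylor--Wiles hypothesis, so we need Theorem~\ref{ithm:A} to compute $\sigma^\circ(\pi')$.

\subsection{Neighbouring types}
The Jordan--H\"older factors of $\sigmabar(\tau)$ sit at vertices of an $f$-dimensional cube, and those of $C=\Lambda_{J'}/\Lambda_J$ make up one face. As in \cite[Prop.~8.1.1]{EGS}, the conjecture comes down to showing that the part of the cohomology corresponding to $C$ is killed by an entry of Frobenius. In \cite{EGS} this is deduced from the Cohen--Macaulay property of patched modules.

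Our observation is that $C$ is also a quotient of a lattice in a second type $\sigma(\widetilde\tau)$, whose cube lies on the other side of the face. The corresponding torsion Galois module therefore has two Breuil--Kisin models, with descent data $\tau$ and $\widetilde\tau$. Comparing them forces the entry of Frobenius to vanish. If there is no type on the other side, we show with the operator $U_v$ that the face does not contribute to cohomology. The only global inputs are the projectivity of cohomology and classical local-global compatibility.

Pairs of neighbouring types appear in \cite[\S10.1]{EGS}, and are organised by the extension graphs of \cite{LLHLM,LMS}. Their deformation rings are compared, in combination with patching, in the multiplicity one theorems of \cite{HW,Le19,LMS}. The bound we use on the distance between two models goes back to Raynaud \cite{Ray}, and the use of $U_v$ to detect Serre weights is classical.

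\subsection{Organisation of the paper}
Section~\ref{sec:types} recalls what we need about lattices in tame types and constructs $\widetilde\tau$. Section~\ref{sec:BK} compares Breuil--Kisin models. Section~\ref{sec:compatible} proves Theorem~\ref{ithm:B} in an abstract form, which is applied to cohomology in Section~\ref{sec:global}. Section~\ref{sec:counter} proves Theorem~\ref{ithm:C}.

\subsection{Notation and conventions}
Let $k$ be the residue field of $F_v$, let $\varpi_v$ be a uniformiser, and let $I\subset G_{F_v}$ be the inertia group. Put
\[q=p^f,\qquad N=q^2-1,\qquad \beta=e/(p-1),\qquad \Gamma=\GL_2(k),\]
and let $B\subset\Gamma$ be the upper triangular subgroup. Our coefficient field is a sufficiently large finite extension $E/\Q_p$, with ring of integers $\cO$ and residue field $\F$. We put $W=W(\F)$ and normalise $\val(p)=1$.

The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and uniformisers correspond to geometric Frobenius elements. The Weil--Deligne representation of $r_\pi|_{G_{F_v}}$ is the parameter of $\pi_v\otimes|\det|^{-1/2}$. If its restriction to $I$ is $\tau$, then $\sigma(\tau)$ is the type contained in $\pi_v$. This is the normalisation of \cite[\S1.2]{CEGSb}. As explained there it is dual to that of \cite{EGS}, which is why we have $\eta$ where \cite[Thm.~7.2.1]{EGS} has $\eta'$.

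\section{Tame types and their lattices}\label{sec:types}

\subsection{Tame characters and genericity}
Let $L$ be obtained from the unramified quadratic extension of $F_v$ by adjoining an $N$th root $\varpi_L$ of $\varpi_v$, and let $l$ be its residue field. Fix $\kappa_0:l\hookrightarrow\F$. For $i\in\Z/2f\Z$ put $\kappa_i=\kappa_0^{p^i}$, and let $\omega_i(g)=\kappa_i(g\varpi_L/\varpi_L)$ for $g\in I$. A \emph{tame character} will mean a character of $I$ of order dividing $N$. We identify it with its Teichm\"uller lift, and by class field theory with a character of $l^\times$, so that $\omega_i$ corresponds to $\kappa_i$. If $\chi^q=\chi$ we also view $\chi$ as a character of $k^\times$.

For a tame character $\chi$, define $t_i(\chi)\in\frac1N\Z/\Z$ by $\chi=\omega_{i+1}^{-Nt_i(\chi)}$. Then $pt_i=t_{i-1}$, and
\[t_i\Bigl(\prod_n\omega_n^{a_n}\Bigr)\equiv-\langle a\rangle_i,\qquad\text{where }\ \langle a\rangle_i:=\sum_{n\ge0}a_{i-n}p^{-n-1}\in\mathbb{R}.\]
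In particular $t_i(\epsbar)\equiv-\beta$. Let $\|\chi\|_i$ be the distance from $t_i(\chi)$ to the nearest integer.

A \emph{tame type} is a sum $\tau=\eta\oplus\eta'$ of tame characters with $\{\eta^q,\eta'^q\}=\{\eta,\eta'\}$. It is \emph{scalar} if $\eta=\eta'$, and then $\sigma(\tau)=\eta\circ\det$. Otherwise it is \emph{principal series} or \emph{cuspidal} according as $\eta^q=\eta$ or $\eta^q=\eta'$, and $\sigma(\tau)$ is $\Ind_B^\Gamma(\eta\otimes\eta')$ or the cuspidal representation attached to $\eta$.

Fix $\rhobar:G_{F_v}\to\GL_2(\F)$, and write $\rhobar^{\semis}|_I=\chi_1\oplus\chi_2$. All of our types will have determinant $\psi:=\chi_1\chi_2\epsbar$.

\begin{defn}\label{defn:generic}
The type $\tau$ is \emph{generic at $i$} if $\|\eta/\eta'\|_i>\beta$. The representation $\rhobar$ is \emph{generic at $i$} if $\|\chi_1/\chi_2\|_i\ge\beta$ and $\{\chi_1,\chi_2\}$ is not of the form $\{\chi,\chi\epsbar^{-1}\}$ with $\chi^q=\chi$. The pair $(\rhobar,\tau)$ is \emph{generic at $i$} if $\tau$ is non-scalar and at least one of $\rhobar$ and $\tau$ is generic at $i$.
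\end{defn}

\begin{rem}
These conditions depend only on $i$ modulo $f$. We have $\|\chi\|_i\ge\beta$ for all $i$ exactly when all the digits of $\chi$ lie in $[e,p-1-e]$. In the notation of \cite[Def.~2.1.1]{EGS}, the first $f$ digits of $(\chi_1/\chi_2)^{\pm1}$ are $r_0+1,\dots,r_{f-1}+1$ if $\rhobar$ is reducible, and $r_0,r_1+1,\dots,r_{f-1}+1$ if it is irreducible. So for $e=1$ we recover that definition, including when $p=3$.
\end{rem}

\subsection{Jordan--H\"older factors and lattices}\label{ss:JH}
Let $\tau$ be non-scalar. Write $\eta/\eta'=\prod_i\omega_i^{c_i}$ with $0\le c_i\le p-1$, and put $\xi_i=\langle c\rangle_i\in(0,1)$, so that
\[t_i(\eta')\equiv t_i(\eta)+\xi_i .\]
In the principal series case we have $c_{i+f}=c_i$, and we put $w=1$. In the cuspidal case we have $c_{i+f}=p-1-c_i$, and we put $w=-1$. A \emph{profile} is a subset $J\subset\Z/2f\Z$ such that $J+f$ is equal to $J$ if $w=1$, and to the complement of $J$ if $w=-1$. With $\delta_J$ its characteristic function, put
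\[(s_i,d_i)=\begin{cases}\bigl(c_i-\delta_J(i-1),\ 0\bigr)&\text{if }i\notin J,\\ \bigl(p-2-c_i+\delta_J(i-1),\ c_i+1-\delta_J(i-1)\bigr)&\text{if }i\in J,\end{cases}\]
and $\mu_J=\eta'\prod_i\omega_i^{d_i}$. Then $s_{i+f}=s_i$ and $\mu_J^q=\mu_J$. Let $\cP_\tau$ be the set of profiles with all $s_i\ge0$. By \cite[\S1]{Dia} (see also \cite[\S\S3.2--3.4]{EGS}), the Jordan--H\"older factors of $\sigmabar(\tau)$ are the pairwise distinct Serre weights
\[\sigmabar_J=(\mu_J\circ\det)\otimes\bigotimes_{i=0}^{f-1}\bigl(\Sym^{s_i}k^2\otimes_{k,\kappa_i}\F\bigr),\qquad J\in\cP_\tau .\]
None of them is Steinberg, that is, has all $s_i=p-1$. Exchanging $\eta$ and $\eta'$ replaces each label $J$ by its complement. Summing the identities $2d_i+s_i=c_i+p\delta_J(i)-\delta_J(i-1)$ gives
\begin{equation}\label{eq:twist}
t_i(\mu_J)\equiv t_i(\eta')-\tfrac12\bigl(\xi_i+\delta_J(i)-\langle s\rangle_i\bigr).
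\end{equation}

The representation $\sigma(\tau)$ has a model over $W[1/p]$. This contains a $\Gamma$-stable $W$-lattice $\Lambda_J$ with cosocle $\sigmabar_J$, unique up to homothety \cite[Lems.~3.1.1, 4.1.1]{EGS}. An inclusion $\Lambda\subset\Lambda'$ is \emph{primitive} if $\Lambda\not\subset p\Lambda'$. For $J,J'\in\cP_\tau$, we say that $J'$ is obtained from $J$ by \emph{adding $j$} if $j\notin J$ and $J'=J\triangle\{j,j+f\}$. We call $\tau$ \emph{regular} unless it is cuspidal with all $c_i\in\{0,p-1\}$. The following is proved in \cite[\S5.2]{EGS}; see in particular Lemma~5.2.1 and Theorem~5.2.4 there.

\begin{prop}\label{prop:EGS}
Let $\tau$ be regular. There are $J_0\in\cP_\tau$, equal to $\varnothing$ if $w=1$, and a normalisation of the $\Lambda_J$ with the following properties.
\begin{enumerate}
\item Each $J\in\cP_\tau$ is reached from $J_0$, within $\cP_\tau$, by successively adding representatives of $J\setminus J_0$ modulo $f$. The lattices along this path form a chain of primitive inclusions.
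\item If $w=1$, and profiles are viewed as subsets of $\Z/f\Z$, then $p^{|J'\setminus J|}\Lambda_{J'}\subset\Lambda_J$ is a primitive inclusion for all $J,J'\in\cP_\tau$.
\end{enumerate}
Moreover, suppose that $J'$ is obtained from $J$ by adding $j$, and rescale so that $\Lambda_J\subset\Lambda_{J'}$ is primitive. Then $p\Lambda_{J'}\subset\Lambda_J$ is a primitive inclusion, and the Jordan--H\"older factors of $\Lambda_{J'}/\Lambda_J$ are the $\sigmabar_{J''}$ with $j\in J''$.
\end{prop}

Whenever $J'$ is obtained from $J$ by adding $j$, as in Theorem~\ref{ithm:B}, it is understood that $\Lambda_J\subset\Lambda_{J'}$ is primitive.

\subsection{The neighbouring type}
Fix $j$ with $c_{j+1}\ne0$, and put
\[\Delta=\frac{q\,\xi_j}{p(q+w)} .\]
Since $q\xi_j\equiv\xi_{j-f}\equiv w\xi_j$, we have $(q-w)\xi_j\in\Z$, and so $N\Delta\in\Z$. Let $\alpha$ be the tame character with $t_{j+1}(\alpha)\equiv\Delta$, and put $\widetilde\tau=\eta\alpha\oplus\eta'\alpha^{-1}$.

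\begin{lem}\label{lem:neighbour}
We have $0<2\Delta\le\xi_{j+1}$, and $\widetilde\tau$ is a tame type, possibly scalar. Every $\sigmabar_J$ with $j\in J$ is a Jordan--H\"older factor of $\sigmabar(\widetilde\tau)$.
\end{lem}

\begin{proof}
Changing $\kappa_0$, we may assume that $j=-1$. From $t_j(\alpha^{q+w})\equiv q\xi_j\equiv w\xi_j$ we get $\alpha^{q+w}=(\eta'/\eta)^w$. Thus $(\eta\alpha)^q$ equals $\eta'\alpha^{-1}$ if $w=1$, and $\eta\alpha$ if $w=-1$. So $\widetilde\tau$ is a tame type.

Put $\widetilde c_0=c_0-1$ and $\widetilde c_i=c_i$ for $0<i<f$, and extend $\widetilde c$ to $\Z/2f\Z$ by the rule for the sign $-w$. The numbers $\xi_{-1},\dots,\xi_{f-1}$ are the unique solution of
\[p\xi_i=c_i+\xi_{i-1}\quad(0\le i<f),\qquad \xi_{f-1}-\tfrac12=w(\xi_{-1}-\tfrac12).\]
Substitution shows that $1+\xi_{-1}-2p\Delta$, followed by the numbers $\xi_i-2p^{-i}\Delta$ for $0\le i<f$, solves the same system for $(\widetilde c,-w)$. Hence $\langle\widetilde c\rangle_0=\xi_0-2\Delta$. This gives the inequality, and shows that the $\widetilde c_i$ are the digits of $\widetilde\tau$.

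Let $J\in\cP_\tau$ contain $-1$, and let $\widetilde J$ be the profile for the sign $-w$ which agrees with $J$ on $\{0,\dots,f-1\}$. Then $-1\notin\widetilde J$, so $\widetilde c_i-\delta_{\widetilde J}(i-1)=c_i-\delta_J(i-1)$ for $0\le i<f$. Thus $(\tau,J)$ and $(\widetilde\tau,\widetilde J)$ have the same $s_i$. They have the same character $\mu$ by \eqref{eq:twist} with $i=0$, since $t_0(\eta')$ and $\frac12\xi_0$ both decrease by $\Delta$. This proves the lemma when $\widetilde\tau$ is non-scalar. If it is scalar then all $\widetilde c_i$ vanish. The conditions $s_i\ge0$ and $-1\notin\widetilde J$ then force $\widetilde J=\varnothing$, and the same formulas give $\sigmabar_J=\eta\alpha\circ\det$.
\end{proof}

\begin{cor}\label{cor:face}
Let $\tau$ be regular, let $J'$ be obtained from $J$ by adding $j$, and suppose that $c_{j+1}\ne0$. Then $C=\Lambda_{J'}/\Lambda_J$ is a quotient of a $W$-lattice in $\sigma(\widetilde\tau)$.
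\end{cor}

\begin{proof}
Let $\widetilde\Lambda\subset\sigma(\widetilde\tau)$ be a lattice with cosocle $\sigmabar_{J'}$. If $f=1$ then $C=\sigmabar_{J'}$ and we are done. If $f>1$ then, by the dual of \cite[Lem.~5.1.9]{EGS}, all multiplicity free representations with cosocle $\sigmabar_{J'}$ are quotients of a single multiplicity free representation $P$. (For weights with all $s_i\le p-2$ this goes back to \cite[\S3]{BP}.) One submodule of $P$ contains another exactly when the same is true of their sets of Jordan--H\"older factors. So Lemma~\ref{lem:neighbour} shows that $P\to C$ factors through $\widetilde\Lambda/p$.
\end{proof}

\section{Breuil--Kisin modules with descent data}\label{sec:BK}

\subsection{Models}
We use the covariant formalism of \cite[\S2]{CEGSa}, with descent data from $L$ to $F_v$. A \emph{torsion module} is a finite-dimensional $\F$-representation $Q$ of $G_{F_v}$ such that $Q^{\semis}|_I$ involves only $\chi_1$ and $\chi_2$. Fontaine's exact functor \cite{Fon} attaches to it an \'etale $\varphi$-module $\cD(Q)$ over $(l\otimes_{\F_p}\F)((u))$, free of rank $\dim Q$, with a semilinear action of $\Gal(L/F_v)$. A \emph{model} of $Q$ is a $\Gal(L/F_v)$-stable $(l\otimes\F)[[u]]$-lattice $\gM\subset\cD(Q)$ with
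\[u^{eN}\gM\subset\varphi^*\gM\subset\gM,\]
where $\varphi^*\gM$ is identified with the span of $\varphi(\gM)$. It has \emph{type $\tau$} if $I$ acts on $\gM/u$ only through $\eta$ and $\eta'$, with arbitrary multiplicities. A sum of two models is a model. A model of type $\tau$ induces, by intersection and image, a model of type $\tau$ of each subquotient of $Q$.

Let $\gM_i\subset\cD_i$ be the components on which $l$ acts through $\kappa_{i+1}$. Then $\varphi$ maps $\gM_i$ to $\gM_{i-1}$, and on these components $I$ acts on $u$ through $\omega_{i+1}$. The shift is chosen so that $M_i:=\gM_i/u$ is the $\kappa_i$-component of the Dieudonn\'e module $\varphi^*\gM/u$. Write $M_{\eta,i}$ for the $\eta$-part of $M_i$. The inclusion $\varphi^*\gM\to\gM$ and the map $u^{eN}:\gM\to\varphi^*\gM$ induce
\[\varphi:M_{\eta,i}\to M_{\eta,i-1},\qquad V:M_{\eta,i-1}\to M_{\eta,i},\qquad \varphi V=V\varphi=0 .\]

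For a nonzero $I$-invariant element $x\in\cD_i$, put
\[\nu(x)=\tfrac1N\max\{n\in\Z: x\in u^n\gM_i\}.\]
Then $\nu(\varphi x)\ge p\nu(x)$. The elements $u^{-N\nu(x)}x$ are exactly the $I$-eigenvectors in $\gM_i\setminus u\gM_i$, and the character $\chi$ of such an element satisfies $t_i(\chi)\equiv\nu(x)$. So $\nu$ determines $\gM_i$, and for a model of type $\tau$ it takes values in $\{t_i(\eta),t_i(\eta')\}+\Z$.

A \emph{Galois lattice of type $\tau$} is a finite free $W$-representation $T$ of $G_{F_v}$ with the following properties: $T/p$ is a torsion module, $T[1/p]$ becomes crystalline over $L$ with Hodge--Tate weights in $\{0,1\}$, and $I$ acts on $D_{\mathrm{cris},L}(T[1/p])$ only through $\eta$ and $\eta'$. Kisin \cite[\S2]{Kis06} attaches to $T$, functorially, a finite free Breuil--Kisin module $\gM(T)$, and $\gM(T)/p$ is a model of $T/p$ of type $\tau$. The Dieudonn\'e module $M(T)=\varphi^*\gM(T)/u$ is a lattice in $D_{\mathrm{cris},L}(T[1/p])$. We decompose it as above. On it $\varphi V$ and $V\varphi$ are $p$ times a unit.

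\subsection{Comparing two models}
An irreducible torsion module $Q$ is unramified over $L$. It therefore has a model $\gM^{\et}$ with $\varphi^*\gM^{\et}=\gM^{\et}$, and $I$ acts on $\gM^{\et}/u$ through $\chi_1$ and $\chi_2$. Its valuation satisfies $\nu^{\et}(\varphi x)=p\nu^{\et}(x)$.

\begin{lem}\label{lem:distance}
The valuations of any two models of $Q$ satisfy $|\nu-\nu'|\le\beta$. If $Q$ is irreducible, then $\nu^{\et}-\beta\le\nu\le\nu^{\et}$.
\end{lem}

\begin{proof}
Let $n$ be the least integer with $u^n\gM\subset\gM'$. By elementary divisors, the corresponding integer for $\varphi^*\gM$ and $\varphi^*\gM'$ is $pn$. Since $u^{n+eN}\varphi^*\gM\subset u^{eN}\gM'\subset\varphi^*\gM'$, we get $pn\le n+eN$, that is, $n\le N\beta$. If $\gM'=\gM^{\et}$, we get $pn\le n$ instead.
\end{proof}

A \emph{wall} at $i$ is a real number $z$ with $2z\equiv t_i(\psi)$ modulo $\Z$. For non-scalar $\tau$, the set $\{t_i(\eta),t_i(\eta')\}+\Z$ contains no wall, and has exactly one element between any two consecutive walls.

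\begin{lem}\label{lem:walls}
Suppose that $\rhobar$ is generic at $i$, and let $z$ be a wall at $i$.
\begin{enumerate}
\item If $Q$ is irreducible, then $\nu^{\et}$ takes no value in $(z,z+\beta)$ on $\cD_i^I$.
\item No nonzero torsion module has a model of scalar type.
\item For any $Q$, the set $\{x\in\cD_i^I:\nu(x)>z\}$ is the same for all models of $Q$ of all non-scalar types.
\end{enumerate}
\end{lem}

\begin{proof}
We have $t_i(\chi_1)+t_i(\chi_2)\equiv2z+\beta$. If either term were congruent to an element of $(z,z+\beta)$, then $\|\chi_1/\chi_2\|_i<\beta$. This proves (1).

For (2) we may take $Q$ irreducible. If it has a model of type $\eta\oplus\eta$, then $t_i(\eta)$ is a wall. By (1) and Lemma~\ref{lem:distance}, every value of $\nu^{\et}$ is congruent to $t_i(\eta)$ or $t_i(\eta)+\beta$. As $\chi_1\chi_2=\eta^2\epsbar^{-1}$, it follows that $\{\chi_1,\chi_2\}=\{\eta,\eta\epsbar^{-1}\}$, which is excluded.

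For (3), suppose first that $Q$ is irreducible. If $\nu^{\et}(x)>z$, then $\nu^{\et}(x)\ge z+\beta$, so $\nu(x)\ge z$, and in fact $\nu(x)>z$ because the type is non-scalar. Thus $\{\nu>z\}=\{\nu^{\et}>z\}$.

In general, given two such models $\gM$ and $\gM'$, put $\gM''=\gM+\gM'$. The operation $\gM\mapsto\{\nu>z\}=(u^n\gM_i)^I$, where $n=\lfloor Nz\rfloor+1$, is exact, since $I$ acts through a group of order prime to $p$. On each graded piece of a composition series of $Q$ we have $\{\nu>z\}\subset\{\nu''>z\}\subset\{\nu^{\et}>z\}$, and we have just seen that these are equalities. Hence $\{\nu>z\}=\{\nu''>z\}$, and the same holds for $\nu'$.
\end{proof}

\begin{cor}\label{cor:exact}
Suppose that $(\rhobar,\tau)$ is generic at $i$. Let $T'\subset T$ be Galois lattices of type $\tau$.
\begin{enumerate}
\item If $pT\subset T'$, then $M_i(T)/M_i(T')$ is the space $M_i$ of the model of $T/T'$ induced by $\gM(T)/p$.
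\item If $T/T'$ is torsion free, then so is $M_i(T)/M_i(T')$.
\item If an endomorphism $g$ of $T$ satisfies $gM_i(T)\subset pM_i(T)$, then $gT\subset pT$.
\end{enumerate}
\end{cor}

\begin{proof}
Two models of type $\tau$ of the same torsion module have the same $i$th component. If $\rhobar$ is generic at $i$, this follows from Lemma~\ref{lem:walls}(3). If $\tau$ is generic at $i$, it follows from Lemma~\ref{lem:distance}, because the possible values of $\nu$ are more than $\beta$ apart.

Now consider a morphism between models of type $\tau$. Its image and the saturation of its image are models of type $\tau$ of the same module. So the $i$th component of its cokernel is $u$-torsion free. Applying this to $\gM(T')/p\to\gM(T)/p$ gives (1). It also gives (2), since in that case the map is injective, and so its $i$th component stays injective modulo $u$. In (3), the image of $g$ on $\gM_i(T)/p$ is saturated and divisible by $u$, hence zero. Therefore $g$ vanishes on $T/p$.
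\end{proof}

\subsection{Vanishing of Frobenius and Verschiebung}
The next proposition takes the place of the patching argument.

\begin{prop}\label{prop:key}
Suppose that $(\rhobar,\tau)$ is generic at $j$ and at $j+1$, and that $c_{j+1}\ne0$. Let $Q$ be a torsion module with a model $\gM$ of type $\tau$ and a model $\widetilde\gM$ of type $\widetilde\tau$. Then the maps $\varphi:M_{\eta,j+1}\to M_{\eta,j}$ and $V:M_{\eta',j}\to M_{\eta',j+1}$ attached to $\gM$ are zero.
\end{prop}

\begin{proof}
If $\rhobar$ is generic at $j$ or at $j+1$, we may assume by Lemma~\ref{lem:walls}(2) that $\widetilde\tau$ is non-scalar. Let $x\in\cD_{j+1}^I$ have $\nu(x)=t$ with $t\equiv t_{j+1}(\eta)$. For the first assertion we must show that $\nu(\varphi x)>pt$.

We claim first that $\widetilde\nu(x)>t+\xi_{j+1}-1$. If $\tau$ is generic at $j+1$, this holds because $\widetilde\nu(x)\ge t-\beta$. If $\rhobar$ is generic at $j+1$, apply Lemma~\ref{lem:walls}(3) to the wall $t+(\xi_{j+1}-1)/2$.

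The values of $\widetilde\nu$ on $\cD^I_{j+1}$ lie in $\{t+\Delta,\ t+\xi_{j+1}-\Delta\}+\Z$. As $0<2\Delta\le\xi_{j+1}$, the largest of these below $t+\Delta$ is $t+\xi_{j+1}-1-\Delta$. So $\widetilde\nu(x)\ge t+\Delta$, and
\[\widetilde\nu(\varphi x)\ge pt+\frac{q\,\xi_j}{q+w}.\]
The right side exceeds $pt+\xi_j/2$, which is a wall at $j$. So if $\rhobar$ is generic at $j$, Lemma~\ref{lem:walls}(3) gives $\nu(\varphi x)>pt$.

If $\tau$ is generic at $j$, then $\xi_j>\beta$, and by Lemma~\ref{lem:distance} it is enough to check that $q\xi_j/(q+w)>\beta$. This is clear when $w=-1$. When $w=1$, both $\xi_j$ and $\beta$ lie in $\frac1{q-1}\Z$, so
\[\frac{q\,\xi_j}{q+1}>\xi_j-\frac1{q+1}\ge\beta+\frac1{q-1}-\frac1{q+1}>\beta .\]

For the second assertion, extend $\psi$ to a finite order character of $G_{F_v}$, and apply $\Hom(-,\gM(\psi\varepsilon^{-1})/p)$ to $\gM$ and $\widetilde\gM$. This gives models of types $\tau$ and $\widetilde\tau$ of the torsion module $Q^\vee\otimes\psi\epsbar^{-1}$. The map $\varphi$ on the $\eta$-part of the first of them is, up to a unit, the transpose of $V$ on the $\eta'$-part of $\gM$. So the second assertion follows from the first.
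\end{proof}

When there is no neighbouring type we will use the following.

\begin{prop}\label{prop:boundary}
Suppose that $\rhobar$ is generic at $i$, and that $\tau$ is non-scalar with $c_i=p-1$. Then for every model of type $\tau$ the maps $\varphi:M_{\eta,i}\to M_{\eta,i-1}$ and $V:M_{\eta',i-1}\to M_{\eta',i}$ are zero.
\end{prop}

\begin{proof}
Since $\varphi V=0$, it suffices to show that $V:M_{\eta,i-1}\to M_{\eta,i}$ is surjective and that $\varphi:M_{\eta',i}\to M_{\eta',i-1}$ is injective. These properties pass to extensions, so we may assume that the torsion module is irreducible.

Put $y=(1-\xi_i)/2$, so that $0<py<1/2$. There is a wall $z$ at $i$ with $t_i(\eta)\equiv z+y$ and $t_i(\eta')\equiv z-y$. The values of $\nu$ on $\cD^I_{i-1}$ then lie in $pz\pm py+\Z$. We now use Lemmas~\ref{lem:distance} and~\ref{lem:walls}(1).

If $\nu(x)=z+y$, then $\nu^{\et}(x)\ge z+\beta$. Thus $\nu(\varphi x)\ge p(z+\beta)-\beta=pz+e$, and so $\nu(\varphi x)\ge p(z+y)+e$. This says that $\varphi(u^{-N\nu(x)}x)\in u^{eN}\gM$, so the class of $u^{-N\nu(x)}x$ is in the image of $V$.

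If $\nu(x)=z-y$, then $\nu^{\et}(x)<z+\beta$, and so $\nu^{\et}(x)\le z$. Thus $\nu(\varphi x)\le pz$, which forces $\nu(\varphi x)=p(z-y)$. This is the required injectivity.
\end{proof}

\section{Compatible modules}\label{sec:compatible}

In this section we isolate the properties of cohomology that we need, and prove the main identity in that generality.

\subsection{Definition and weight elimination}
For a $W[\Gamma]$-module $H$ write $H(\Lambda)=\Hom_\Gamma(\Lambda,H)$, and let $H^{\eta,\eta'}$ be the $\eta\otimes\eta'$-eigenspace of $B$. The element $\Sigma=\sum_{a\in k}\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ of $W[\Gamma]$ maps $H^{\eta',\eta}$ to $H^{\eta,\eta'}$.

\begin{defn}\label{defn:compatible}
A \emph{compatible module} is a finitely generated projective $W[\Gamma]$-module $H$, with a commuting continuous action of $G_{F_v}$, which has the following two properties.
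\begin{enumerate}
\item For each tame type $\tau$ of determinant $\psi$, scalar or not, and each $W$-lattice $\Lambda\subset\sigma(\tau)$, the module $H(\Lambda)$ is a Galois lattice of type $\tau$.
\item For each principal series type $\eta\oplus\eta'$ of determinant $\psi$ there is a $G_{F_v}$-equivariant isomorphism $\Pi:H^{\eta,\eta'}\to H^{\eta',\eta}$ such that, on $M(H^{\eta,\eta'})$, the operator $U_v=\Sigma\Pi$ satisfies
\[U_vM_{\eta,i}=\varphi^fM_{\eta,i+f}\quad\text{and}\quad U_vM_{\eta',i}=V^fM_{\eta',i-f}\qquad\text{for all }i.\]
\end{enumerate}
\end{defn}

Fix such an $H$. As it is projective, $\Hom_\Gamma(-,H/p)$ is exact on $\F[\Gamma]$-modules, and $\Hom_\Gamma(\Lambda,H/p)=H(\Lambda)/p$ for every lattice $\Lambda$.

\begin{lem}\label{lem:elim}
Suppose that $\rhobar$ is generic at $i$. If $\sigmabar$ is a non-Steinberg Serre weight with central character $\psi$ and $s_i=p-1$, then $\Hom_\Gamma(\sigmabar,H/p)=0$.
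\end{lem}

\begin{proof}
Let $\eta\otimes\eta'$ be the highest weight of $\sigmabar$. Then $\eta\oplus\eta'$ is a principal series type with $c_i=c_{i+f}=p-1$. By Proposition~\ref{prop:boundary} and Definition~\ref{defn:compatible}(2), the operator $U_v$ maps $M_i(H^{\eta,\eta'})$ into $pM_i(H^{\eta,\eta'})$. By Corollary~\ref{cor:exact}(3) it is divisible by $p$. So $\Sigma:H^{\eta',\eta}/p\to H^{\eta,\eta'}/p$ is zero. This map is obtained by applying $\Hom_\Gamma(-,H/p)$ to the mod $p$ intertwining operator $\Ind_B^\Gamma(\eta\otimes\eta')\to\Ind_B^\Gamma(\eta'\otimes\eta)$, whose image is $\sigmabar$ \cite{CL}. The lemma follows by exactness.
\end{proof}

\subsection{The main identity}

\begin{thm}\label{thm:local}
Let $H$ be a compatible module, let $\tau$ be regular, and suppose that $(\rhobar,\tau)$ is generic at $j$ and at $j+1$. If $J'$ is obtained from $J$ by adding $j$, then
\[\varphi M_{\eta,j+1}\bigl(H(\Lambda_J)\bigr)=M_{\eta,j}\bigl(H(\Lambda_{J'})\bigr).\]
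\end{thm}

\begin{proof}
Put $T=H(\Lambda_J)$ and $T'=H(\Lambda_{J'})$, so that $pT\subset T'\subset T$. We first show that
\begin{equation}\label{eq:incl}
\varphi M_{\eta,j+1}(T)\subset M_{\eta,j}(T'),\qquad VM_{\eta',j}(T)\subset M_{\eta',j+1}(T').
\end{equation}
Let $C=\Lambda_{J'}/\Lambda_J$. Sending $g$ to the reduction of $pg:\Lambda_{J'}\to H$ embeds $T/T'$ in $\Hom_\Gamma(C,H/p)$.

Suppose that $c_{j+1}=0$. Then $\xi_{j+1}<1/p<\beta$, so it is $\rhobar$ that is generic at $j+1$. Every $J''\in\cP_\tau$ containing $j$ has $s_{j+1}=p-1$. By Proposition~\ref{prop:EGS} and Lemma~\ref{lem:elim} we get $T=T'$, and \eqref{eq:incl} is trivial.

Suppose that $c_{j+1}\ne0$. By Corollary~\ref{cor:face}, $T/T'$ embeds in $H(\widetilde\Lambda)/p$ for a lattice $\widetilde\Lambda\subset\sigma(\widetilde\tau)$. It therefore has a model of type $\widetilde\tau$. It also has the model of type $\tau$ induced by $\gM(T)/p$. Now \eqref{eq:incl} follows from Proposition~\ref{prop:key} and Corollary~\ref{cor:exact}(1).

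Exchanging $\eta$ and $\eta'$ replaces profiles by their complements. After this exchange, \eqref{eq:incl} applies to the primitive inclusion $\Lambda_{J'}\subset p^{-1}\Lambda_J$, that is, with $(T',pT)$ in place of $(T,T')$. Its second half then reads $VM_{\eta,j}(T')\subset pM_{\eta,j+1}(T)$. Applying $\varphi$ and dividing by $p$ gives $M_{\eta,j}(T')\subset\varphi M_{\eta,j+1}(T)$, as required.
\end{proof}

\section{Breuil's lattice conjecture}\label{sec:global}

\subsection{Cohomology}
Let $F$, $v$, $D$ and $\pi$ be as in the introduction. If $D$ is definite, let $\Omega$ be a point and $n=0$. Otherwise let $\Omega=\mathbb{C}\setminus\mathbb{R}$ and $n=1$. Let $K_1$ be the kernel of $\GL_2(\cO_{F_v})\to\Gamma$, let $K^v$ be a compact open subgroup away from $v$, and put
\[X=D^\times\backslash\bigl(\Omega\times(D\otimes_F\mathbb{A}_F^\infty)^\times\bigr)/K^vK_1 .\]
We ask only that $K^v$ be small enough for the stabilisers in $\Gamma$ of the points of $X$ to be central. In the definite case this costs nothing, since the integrality of a function does not depend on the level at which it is viewed.

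Let $\T$ be the $\cO$-algebra generated by the Hecke operators at good places acting on $H^*(X,\cO)$. Let $\m$ be the maximal ideal attached to $\pi$, and put $S=H^n(X,\cO)_\m$. We work in one of the following two cases.
\begin{itemize}
\item[(I)] $D$ is indefinite and $\rbar_\pi^{\semis}$ is not a twist of $1\oplus\epsbar$. We put $H=S$, with the action of $G_F$ on \'etale cohomology.
\item[(D)] $D$ is definite and $\rbar_\pi$ is absolutely irreducible. By \cite{Car94} the Galois representations of the eigenforms in $S$ arise from a representation $r_\m$ on a free $\T_\m$-module of rank two. We put $H=r_\m\otimes_{\T_\m}S$.
\end{itemize}
In both cases
\begin{equation}\label{eq:decomp}
H[1/p]=\bigoplus_{\pi'}r_{\pi'}\otimes(\pi'^{\,\infty})^{K^vK_1},
\end{equation}
where $\pi'$ runs over the cuspidal representations of parallel weight two with $\rbar_{\pi'}^{\semis}\cong\rbar_\pi^{\semis}$. In case (I) this is \cite[\S2]{Car86}, once the Galois action has been twisted through the action of the centre to match our normalisation of $r_{\pi'}$.

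\begin{prop}\label{prop:compatible}
The module $H$ is compatible.
\end{prop}

\begin{proof}
The stabilisers in $\Gamma$ have order prime to $p$, so $R\Gamma(X,\cO)$ is a perfect complex of $W[\Gamma]$-modules. Its localisation at $\m$ is a direct summand. This summand is concentrated in degree $n$, because in case (I) the eigensystems in degrees $0$ and $2$ belong to twists of $1\oplus\epsbar$. So $S$ is $W$-free and of finite projective dimension over $W[\Gamma]$, and is therefore projective. Hence so is $H$.

Property (1) follows from \eqref{eq:decomp} and local-global compatibility at $v$ \cite{Sai,Kis08,Ski}. This says that $r_{\pi'}|_{G_{F_v}}$ is potentially semistable, with Hodge--Tate weights $0$ and $1$, and with the Weil--Deligne representation attached to $\pi'_v$.

For (2), take $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi_v&0\end{smallmatrix}\right)$, so that $U_v$ is the usual Hecke operator. If $\pi'$ contributes to $H^{\eta,\eta'}$, then its Weil--Deligne representation is $\mu\oplus\mu'$, with $\mu|_I=\eta$ and $\mu'|_I=\eta'$. Computing on the Jacquet module, we find that $U_v$ acts by
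\[\mu(\varpi_v)=\zeta\, q\,\mu'(\varpi_v)^{-1},\]
where $\zeta$ is the scalar by which the central element $\varpi_v$ acts. On $D_{\mathrm{cris},L}$, a Weil group element corresponding to $\varpi_v$ acts as $g\varphi^f$ with $g\in\Gal(L/F_v)$. Thus $U_v=g\varphi^f$ on the $\eta$-part, and $U_v=\zeta g^{-1}(p\varphi^{-1})^f$ on the $\eta'$-part. Both $g$ and the central element $\varpi_v$ act by automorphisms of $M(H^{\eta,\eta'})$, and (2) follows.
\end{proof}

\subsection{The lattice of an eigenform}
Let $\tau$ be non-scalar. Fix any $E$-linear $G_F\times\Gamma$-equivariant embedding of $r_\pi\otimes\sigma(\tau)$ in the $\pi$-summand of \eqref{eq:decomp}. For $J\in\cP_\tau$ put
\[T_J=\{y\in r_\pi: y\otimes\Lambda_J\subset H\},\]
which is a $G_F$-stable $\cO$-lattice in $r_\pi$.

\begin{thm}\label{thm:eigenform}
Suppose that we are in case {\em (I)} or {\em (D)}, that $\tau$ is regular, and that $(\rhobar,\tau)$ is generic at $j$ and at $j+1$. If $J'$ is obtained from $J$ by adding $j$, then $\varphi M_{\eta,j+1}(T_J)=M_{\eta,j}(T_{J'})$.
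\end{thm}

\begin{proof}
We have $T_J=r_\pi\cap H(\Lambda_J)$, and similarly for $J'$. By Corollary~\ref{cor:exact}(2), for $i=j,j+1$ the module $M_i(T_J)$ is the intersection of $M_i(H(\Lambda_J))$ with $D_{\mathrm{cris},L}(r_\pi)$, and similarly for $J'$. Since $\varphi$ is injective and maps $D_{\mathrm{cris},L}(r_\pi)$ onto itself, the result follows from Theorem~\ref{thm:local} and Proposition~\ref{prop:compatible}.
\end{proof}

Assume now that $\rbar_\pi$ is absolutely irreducible, so that $r_\pi$ has a unique $G_F$-stable $\cO$-lattice $T$ up to homothety. The lattice induced by cohomology is
\[\sigma^\circ(\pi)=\{x\in\sigma(\tau):T\otimes x\subset H\}.\]
In case (D) our embedding comes from an embedding $\sigma(\tau)\subset S[1/p]$, and $\sigma^\circ(\pi)$ is homothetic to $\sigma(\tau)\cap S$. Each $M_{\eta,j}(T)$ is free of rank one over $\cO$. Define $x_j\in\cO$, up to a unit, by $\varphi M_{\eta,j+1}(T)=x_jM_{\eta,j}(T)$. If $w=1$, the descent data show that $x_{j+f}$ and $x_j$ agree up to a unit.

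\begin{defn}\label{defn:lattice}
If $\tau$ is regular, normalise the $\Lambda_J$ as in Proposition~\ref{prop:EGS}, let $x_J$ be the product of the $x_j$ over representatives of $J\setminus J_0$ modulo $f$, and put
\[\sigma^\circ(T)=\sum_{J\in\cP_\tau}x_J\,\cO\otimes_W\Lambda_J .\]
If $\tau$ is not regular, then by \cite[Lem.~3.3.1]{EGS} exactly one $\sigmabar_J$ has no $s_i$ equal to $p-1$. In this case $\sigma^\circ(T)$ is the lattice, unique up to homothety, whose reduction has this weight as its socle.
\end{defn}

For $e=1$ this is the lattice defined in \cite[\S8.2]{EGS}, and for $w=1$ it is \eqref{eq:breuil}.

\begin{thm}\label{thm:main}
Suppose that $\rbar_\pi$ is absolutely irreducible and that $(\rhobar,\tau)$ is generic at every $i$. Then $\sigma^\circ(\pi)$ is homothetic to $\sigma^\circ(T)$.
\end{thm}

\begin{proof}
Suppose that $\tau$ is regular, and write $T_J=a_JT$ with $a_J\in E^\times$. Then $a_J$ generates $\{a\in E:a\Lambda_J\subset\sigma^\circ(\pi)\}$, so $\sigma^\circ(\pi)=\sum_Ja_J\,\cO\otimes\Lambda_J$ by \cite[Prop.~4.1.4]{EGS}. If $J'$ is obtained from $J$ by adding $j$, then Theorem~\ref{thm:eigenform} says that $a_{J'}\cO=x_ja_J\cO$. By Proposition~\ref{prop:EGS}(1) we conclude that $a_J\cO=x_Ja_{J_0}\cO$ for all $J$.

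If $\tau$ is not regular then it is generic at no $i$, so $\rhobar$ is generic at every $i$. The reduction of $\sigma^\circ(\pi)$ embeds in $(H/p)^{\oplus2}$. By Lemma~\ref{lem:elim}, no weight in its socle has any $s_i$ equal to $p-1$.
\end{proof}

\section{Failure of locality in the residually reducible case}\label{sec:counter}

\subsection{Two forms with the same local Galois representation}
Let $F=\Q(\sqrt5)$ and $p=7$, so that $e=1$ and $f=2$. Let $D$ be ramified exactly at the two infinite places. The elliptic curve $X_0(49)$ has complex multiplication by $\Q(\sqrt{-7})$, a rational $7$-isogeny, and minimal discriminant $-7^3$. Let $\pi$ be the transfer to $D^\times$ of the base change to $F$ of its newform. Then $\pi$ is unramified outside $v$, and $\rbar_\pi$ is reducible. We have $r_\pi=\Ind_{G_{F'}}^{G_F}\theta$ for an algebraic Hecke character $\theta$ of $F'=F(\sqrt{-7})$.

The discriminant shows that the inertial type at $v$ is $\tau=\eta\oplus\eta^{-1}$ with $\eta$ of order $4$. As $4$ divides $q-1=48$, this is a principal series type, with all $c_i=3$. So $\tau$ is generic at every $i$. Since $v$ ramifies in $F'$, the character $\chi_1/\chi_2$ has order two, and $\rhobar$ is generic at every $i$ as well. Viewing profiles as subsets of $\{0,1\}$, we see that $\sigmabar_{\{0\}}$ and $\sigmabar_{\{1\}}$ both have $s_0=s_1=2$.

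By weak approximation there is a quadratic character $\lambda$ of $G_{F'}$ which is trivial on the decomposition group above $v$, and which is ramified at exactly one of the two places above some prime of $F$ that splits in $F'$. Let $\pi'$ be the transfer to $D^\times$ of the automorphic induction of $\theta\lambda$. Then $r_{\pi'}|_{G_{F_v}}\cong r_\pi|_{G_{F_v}}$. The ramification of $\lambda$ shows that $\rbar_{\pi'}$ is absolutely irreducible.

Let $\sigma^\circ(\pi)$ be the lattice of $\cO$-valued functions in the copy of $\sigma(\tau)$ in $\pi$ of maximal level away from $v$. Let $\sigma^\circ(\pi')$ be defined in the same way from any copy of $\sigma(\tau)$ in $\pi'$.

\begin{thm}\label{thm:counter}
There is no $G_{F_v}$-stable lattice $T\subset r_\pi$ for which $\sigma^\circ(\pi)$ is homothetic to $\sigma^\circ(T)$. In particular, $\sigma^\circ(\pi)$ and $\sigma^\circ(\pi')$ are not homothetic.
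\end{thm}

\begin{proof}
The second assertion follows from the first and from Theorem~\ref{thm:main} for $\pi'$. To prove the first, we compare the socles of the reductions of the two lattices.

A maximal order $\cO_D$ has class number one, and its group $G$ of units of norm one is the binary icosahedral group, of order $120$ \cite[Ch.~V]{Vig}. At maximal level away from $v$ we therefore have $X=\cO_D^\times\backslash\Gamma$. So the reduction of $\sigma^\circ(\pi)$ embeds in $\Ind_G^\Gamma\F$, and each weight in its socle has nonzero $G$-coinvariants.

The restriction to $G\subset\SL_2(\F_{49})$ of a weight with $s_0=s_1=2$ is the tensor product of $\Sym^2$ with its Frobenius twist. Since $7$ is inert in $F$, these are the reductions of the two Galois conjugate three-dimensional representations of $A_5$. As $7\nmid120$, they are irreducible, self-dual and non-isomorphic, so their tensor product has no coinvariants. Hence neither $\sigmabar_{\{0\}}$ nor $\sigmabar_{\{1\}}$ lies in the socle of the reduction of $\sigma^\circ(\pi)$.

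Now let $T$ be any $G_{F_v}$-stable lattice. The representation $r_\pi$ is isomorphic to its twist by the quadratic character of $F'/F$, and this twist exchanges $\eta$ and $\eta^{-1}$. So the two Frobenius eigenvalues have the same valuation, and $\val(x_0x_1)=1$. Also $0\le\val(x_j)\le1$. After exchanging the two embeddings if necessary, we have $\val(x_0)>0$.

On lattices in $\sigma(\tau)$, the functor $\Hom_\Gamma(\Lambda_J,-)$ agrees with the exact functor represented by the projective cover of $\sigmabar_J$. Together with Proposition~\ref{prop:EGS}(2), this shows that $x_J\Lambda_J$ is the largest multiple of $\Lambda_J$ in $\sigma^\circ(T)$. It also shows that $\sigmabar_J$ occurs in the image of $x_0\Lambda_{\{0\}}$ in the reduction of $\sigma^\circ(T)$ exactly when
\[\val(x_0)+|J\setminus\{0\}|=\val(x_J).\]
This holds only for $J=\{0\}$. Therefore $\sigmabar_{\{0\}}$ lies in the socle of the reduction of $\sigma^\circ(T)$, and the two lattices are not homothetic.
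\end{proof}

\end{document}
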